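# Isometric embedding into rectilinear space: dimension three is easy, dimension four is hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every fixed $k$, the complexity of deciding whether a finite metric space embeds isometrically into $\ell_1^k$. The problem is solvable in polynomial time for $k=3$ and is strongly NP-complete for $k\ge4$. We also show that $\ell_1^k$ has no Menger-type finite criterion when $k\ge3$.

## 1. Introduction

Throughout, *embedding* means isometric embedding. An input is a metric space $(X,d)$ with $n$ points and rational distances, and running time counts bit operations. The *order of congruence* of a space is the least $c$ such that a finite metric embeds in it whenever all its subspaces with at most $c$ points do.

**Previous results.**

- The order of congruence of $\ell_1^2$ is finite (Malitz and Malitz [11]) and equals six (Bandelt and Chepoi [2]). Embeddability into $\ell_1^2$ can be decided with $O(n^2)$ arithmetic operations [6, 9].
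- With unrestricted dimension, $\ell_1$-embeddability is NP-complete; see Avis and Deza [1].
- Edmonds [8] proved that embedding into $\ell_\infty^3$ is NP-complete and that this space has infinite order of congruence.
- The complexity for $\ell_1^3$ is recorded as open in [6]. I know of no earlier polynomial algorithm or hardness proof for any fixed $k\ge3$.
- For $k\ge 3$, the known lower bounds on the order of congruence of $\ell_1^k$ were quadratic in $k$, and finiteness was open; see [2, 3] and [7, Chapter 11].

**New results.**

**Theorem 1.** There is a polynomial-time algorithm that decides whether a finite metric space embeds into $\ell_1^3$, and finds an embedding if one exists.

**Theorem 2.** For every fixed $k\ge4$, embeddability into $\ell_1^k$ is NP-complete, even when all distances are integers of size $O(n)$.

**Theorem 3.** For every $q\ge1$ there is a metric space with $3q+2$ points that embeds into no $\ell_1^k$, although all its proper subspaces embed into $\ell_1^3$. Hence $\ell_1^k$ has infinite order of congruence for every $k\ge3$.

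The exponent in Theorem 1 is very large, and I make no attempt to reduce it.

**Method.** Boulin and Bücher [5] recover the loadings of a max-linear factor model from its tail correlations $\sum_a\min(A_{ja},A_{\ell a})$. They use *pure variables*, that is, rows supported on one coordinate, a notion they adapt from [4]. Their key idea has two parts:

- In $k$ coordinates, $k$ nonzero rows with pairwise zero correlations must be pure.
- Correlation with a pure row reveals one coordinate of every other row.

The same kernel appears in rectilinear geometry [7, 10]. If $r$ is the origin and $x,y\ge0$, then
$$K(x,y):=\tfrac12\big(d(r,x)+d(r,y)-d(x,y)\big)=\sum_a\min(x_a,y_a).\tag{1}$$
For Theorem 2 we plant pure points to fix the axes. For Theorem 1 we repeatedly read off a coordinate from a pure point and subtract its contribution from $K$. In dimension three, thirteen reference points can replace a missing pure point (Section 5). Sections 6 and 7 show that polynomially many values of the resulting real parameters suffice.

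## 2. Notation

When an embedding is fixed, we identify points with their images. Vectors are compared coordinatewise, and $p<q$ means strict inequality in every coordinate. We write $\mathbf e_a$ for the unit vectors, $\mathbf 1$ for their sum, and $\Sigma p$ for the coordinate sum of $p$.

A point $z$ is *between* $x$ and $y$ if $d(x,z)+d(z,y)=d(x,y)$. In $\ell_1^k$ this means that it is between them in every coordinate.

For nonempty $A\subseteq X$, let $A^-$ and $A^+$ be its coordinatewise minimum and maximum. Put
$$m(A)=\Sigma A^-,\qquad M(A)=\Sigma A^+,\qquad W(A)=M(A)-m(A).$$
We call $W(A)$ the *width* of $A$. Let $\tau(A)$ be half the length of a shortest closed tour through $A$. A tour traverses the range of each coordinate at least twice, so
$$W(A)\le\tau(A),\qquad\text{with equality if }|A|\le3.\tag{2}$$

A *graded space* is a metric space with a height function $h$. A *graded embedding* is an embedding with $\Sigma x=h(x)$ for all $x$. It satisfies
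$$E(x,y):=\tfrac12\big(d(x,y)+h(x)-h(y)\big)=\sum_a(x_a-y_a)^+.$$

## 3. Proof of Theorem 3

Take a point $s$ of height $0$, triples $T_1,\dots,T_q$ with $T_i$ at height $3i-2$, and a point $t$ of height $3q-1$. Distinct points of the same height have distance 2. All other distances are height differences.

Suppose this space embeds into some $\ell_1^k$. Translate and reflect so that $0=s\le t$. Every point is between $s$ and $t$, so the embedding is graded. Therefore $x\le y$ whenever $h(x)<h(y)$. By (2),
$$3q=\sum_iW(T_i)\le d(s,t)=3q-1,$$
a contradiction.

For the proper subspaces, use the two placements
$$T_i'=\{(i-1)\mathbf 1+\mathbf e_a:a=1,2,3\},\qquad T_i''=\{i\mathbf 1-\mathbf e_3-\mathbf e_a:a=1,2,3\}$$
in $\mathbb R^3$, with $s=0$ and $t=q\mathbf 1-\mathbf e_3$.

- If $t$ is deleted, use all the $T_i'$.
- If $s$ is deleted, use all the $T_i''$.
- If a point of $T_j$ is deleted, use $T_i'$ for $i<j$ and $T_i''$ for $i>j$. Put the other two points of $T_j$ at $(j-1)\mathbf 1+\mathbf e_1$ and $(j-1)\mathbf 1+\mathbf e_2$.

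In each case the heights and the distances within levels are correct, and consecutive levels are ordered coordinatewise. So these are embeddings. In particular, $d$ is a metric. ∎

## 4. Proof of Theorem 2

For membership in NP, guess the order of the points in each coordinate and solve a linear program. For hardness we reduce from 3-SAT.

### Fixing two planes

Let $Y$ be a finite set with distances $d$ and functions $u,u':Y\to\{7,\dots,N\}$. Adjoin the anchors
$$0,\quad \mathbf e_1,\dots,\mathbf e_k,\quad P=N(\mathbf e_1+\mathbf e_2),\quad Q=N(\mathbf e_3+\mathbf e_4),\quad T=P+Q+\sum_{a>4}\mathbf e_a$$
with their $\ell_1$ distances. Give $y\in Y$ the same distances to the anchors as the vector $\frac12(u(y),u(y),u'(y),u'(y),0,\dots,0)$ has.

Consider any embedding of this space into $\ell_1^k$. All points are between the anchors $0$ and $T$, so we may assume that $0$ is the origin and all points are nonnegative. By (1), the $k$ anchors $\mathbf e_a$ have disjoint supports. After permuting coordinates they are therefore the unit vectors.

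The zeros of $K(\mathbf e_a,\cdot)$ now show that $P$, $Q$ and $y$ are supported on $\{1,2\}$, $\{3,4\}$ and $\{1,2,3,4\}$, respectively. Hence
$$u(y)=K(y,P)\le y_1+y_2,\qquad u'(y)=K(y,Q)\le y_3+y_4.$$
Both are equalities, since $\|y\|_1=u(y)+u'(y)$. Write $\Delta u=u(x)-u(y)$, and similarly for other functions. Then $v(y)=y_1-y_2$ and $v'(y)=y_3-y_4$ satisfy
$$d(x,y)=\max(|\Delta u|,|\Delta v|)+\max(|\Delta u'|,|\Delta v'|)\qquad(x,y\in Y).\tag{3}$$
Conversely, a solution of (3) with $|v|,|v'|\le5$ gives an embedding, because the coordinates $(u\pm v)/2$ and $(u'\pm v')/2$ then lie in $[1,N]$.

### The construction

The set $Y$ is a disjoint union of *cells*. Each clause has a cell $\{A,B,C\}$. A variable with $q-1\ge1$ occurrences has $2q$ two-point cells, called *twins* and numbered $1,\dots,2q$. Its twins form

- the *first couples* $(1,2),(3,4),\dots,(2q-1,2q)$, and
- the *second couples* $(2,3),(4,5),\dots,(2q,1)$.

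Reserve the couples $(1,2)$ and $(2,3)$. Assign a first couple of the appropriate variable to each of the first two literals of a clause, and a second couple to its third literal. Use only unreserved couples, each at most once.

The functions $u,u'$ are constant on twins. We first define them on groups of cells, up to translation.

*Groups for $u$.* A clause forms a group with its two first couples. Put the first literal's twins at $-11,-7$, the points $A,B,C$ at $0,0,2$, and the second literal's twins at $8,12$. The twin at $-7$ or $8$ has odd index if its literal is positive, and even index otherwise. Every remaining first couple is a group whose twins are 4 apart, except that twins 1 and 2 have equal $u$.

*Groups for $u'$.* A clause forms a group with its second couple. Put $A,B,C$ at $0$ and the twins at $6,10$. The twin at $6$ has even index if the literal is positive, and odd index otherwise. Every remaining second couple is a group whose twins are 4 apart.

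For each of $u,u'$, place the groups one after another with gaps of 10, starting at 7. For $u'$, place the couples $(2,3)$ first, with twin 2 below twin 3.

Set $d=8$ for distinct points of a cell. For points of different cells set $d=|\Delta u|+|\Delta u'|$, adding 4 when the cells are twins 1 and 2 of one variable.

For points of different cells, (3) is equivalent to
$$|\Delta v|\le|\Delta u|,\qquad|\Delta v'|\le|\Delta u'|,\tag{4}$$
except that the first condition becomes $|\Delta v|=4$ between twins 1 and 2. For this exceptional pair, the second condition follows by passing through twin 3, whose $u'$-value lies between theirs.

### A solution of (3) gives a satisfying assignment

We use the following inequality for real numbers:
$$|p-p'|+|s-s'|\le\max\big(|p-s|+|p'-s'|,\ |p-s'|+|p'-s|\big).\tag{5}$$
Let $t_i$ be the value of $|\Delta v|$ within twin $i$ of a variable. The value of $|\Delta v'|$ there is $8-t_i$. By (4) and (5), $t_i+t_j\le8$ on first couples and $t_i+t_j\ge8$ on second couples. Summing shows that all these are equalities.

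Both points of twin 1 are at $v$-distance 4 from a point of twin 2, so $t_1\in\{0,8\}$. Thus $t_i=t_1$ for odd $i$, and $t_i=8-t_1$ for even $i$. Declare the variable true if $t_1=0$.

Suppose all three literals of a clause are false. Then the twins at $u=-7$ and $u=8$ have $|\Delta v|=8$, and the twin at $u'=6$ has $|\Delta v'|=8$.

Applying (4) and (5) to the first twin gives $|v(A)-v(B)|\le6$. The second twin gives the same bound for $AC$ and $BC$. The third gives $|\Delta v'|\le4$ for all three pairs, so (3) forces $|\Delta v|\ge4$ for all three. But three reals cannot have all pairwise distances in $[4,6]$.

### A satisfying assignment gives a solution of (3)

Choose the $t_i$ according to the assignment. If $t_i=8$, give twin $i$ the values $v=\pm4$ and $v'=0$. Otherwise give it $v=0$ and $v'=\pm4$. In each clause choose a true literal and use the corresponding row:

| True literal | $v(A),v(B),v(C)$ | $v'(A),v'(B),v'(C)$ |
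|---|---|---|
| first | $-4,\ 4,\ 0$ | $-2,\ -2,\ 2$ |
| second | $-3,\ 1,\ 5$ | $-2,\ 2,\ -2$ |
| third | $-2,\ -2,\ 2$ | $-4,\ 4,\ 0$ |

Substitution verifies (3) within cells, and (4), including its exception, for consecutive cells of a group. Other pairs in a group follow by the triangle inequality. Pairs in different groups follow from $|v|,|v'|\le5$.

Thus the constructed distances are realized in $\ell_1^k$ exactly when the formula is satisfiable. They are integers of size $O(|Y|)$. If they do not form a metric, the formula is unsatisfiable, and we output the five-point space of Theorem 3 instead. ∎

## 5. Sweeping with pure points

From now on $k=3$. To *guess* means to try polynomially many possibilities.

Call $S\subseteq X$ a *half-space* if both $S$ and its complement are closed under betweenness. Every threshold set of a coordinate of an embedding is a half-space.

By two applications of the Erdős–Szekeres theorem, any 17 points of $\mathbb R^3$ include one that is between two others. So if $X$ embeds, its half-spaces shatter no 17-point set, and by the Sauer–Shelah lemma there are $O(n^{16})$ of them. We list them by adding one point at a time, and reject $X$ if the Sauer–Shelah bound is ever exceeded. We may therefore guess any bounded number of threshold sets.

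**Lemma 4.** Let $Z\subset\mathbb R^3$ be finite and contain a nonzero point. There are sets $\emptyset\ne V\subseteq U\subseteq Z\setminus\{0\}$ with $|U|\le13$ and the following property. Suppose $x\in Z$, and $x_a$ is strictly between $0$ and $v_a$ for some $v\in V$. Then the linear equations
$$\langle\operatorname{sgn}(x-u),\xi-u\rangle=\|x-u\|_1,\qquad \xi_b=u_b\ \text{ whenever }x_b=u_b,$$
taken over all $u\in U\cup\{0\}$, force $\xi_a=x_a$.

*Proof.* For each of the twelve regions $\{\pm x_b>0,\ \pm x_c>0\}$ that meets $Z$, put into $U$ a point of $Z$ in that region minimizing $|x_b|+|x_c|$. Also add any nonzero point of $Z$. Draw an arc $u\to u'$ if, in two coordinates, $u$ is strictly between $0$ and $u'$. Let $V$ be a strong component of this digraph on $U$ with no entering arc.

Let $\xi$ be a solution, put $\delta=\xi-x$, and suppose $\delta_a\ne0$. On the support of $\delta$, each vector $\operatorname{sgn}(x-u)$ has entries $\pm1$ and is orthogonal to $\delta$. So the support contains some $b\ne a$.

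On that support, any two of the sign vectors are equal or opposite. Otherwise, because the support has at most three elements, their sum or difference would have exactly one nonzero entry there and could not be orthogonal to $\delta$.

Reflect so that $x_a,x_b>0$. Every point of $U$ is then smaller than $x$ in both coordinates $a,b$ (*near*) or larger in both (*far*). The point $v$ is far. The point $u$ chosen for the region $\{x_a>0,x_b>0\}$ is near, so $u\to v$ and hence $u\in V$. A path from $v$ to $u$ contains an arc from a far point to a near point. This is impossible, since one of the two coordinates defining that arc is $a$ or $b$. ∎

**Proposition 5.** Given $(X,d)$ and a finite set $\Gamma\subset\mathbb Q$, a polynomial-time algorithm either finds an embedding or reports failure. It succeeds whenever some embedding has all its widths in $\Gamma$.

*Proof.* **States and moves.** Let $\alpha$ range over $\pm1,\pm2,\pm3$. A *state* is a matrix $K$ indexed by $X$, together with six sets $P_\alpha\subseteq X$ satisfying $P_\alpha\cap P_{-\alpha}=\emptyset$.

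A *move* is given by functions $\zeta_\alpha:X\to[0,\infty)$ vanishing outside $P_\alpha$. It subtracts $\sum_\alpha\min(\zeta_\alpha(x),\zeta_\alpha(y))$ from $K(x,y)$. It also deletes from $P_\alpha$ the points where $\zeta_\alpha$ is not maximal.

Fix $r\in X$. In an *initial* state, $K$ is the matrix defined from $d$ in (1), and the $P_\alpha$ are half-spaces.

Suppose a sequence of moves leads from an initial state to $K=0$, and let $F_\alpha$ be the sum of its functions $\zeta_\alpha$. For fixed $\alpha$, a later function is positive only where all earlier ones are maximal. So no two of them order a pair of points oppositely, and the minima add up. The initial matrix is therefore $\sum_\alpha\min(F_\alpha(x),F_\alpha(y))$. Since $F_a$ and $F_{-a}$ have disjoint supports, $(F_a-F_{-a})_{a=1}^3$ is an embedding.

It remains to find such a sequence when some embedding $f$ has all widths in $\Gamma$.

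**True states.** Write $x_{-a}=-x_a$. For nonempty $A\subseteq X$, let $\pi(x)$ be the point of the box $[A^-,A^+]$ nearest to $x$, and put $\rho(x)=x-\pi(x)$. A state is *true for $A$* if each $P_\alpha$ is $\{x:x_\alpha>\max_{y\in A}y_\alpha\}$ or $\{x:x_\alpha\ge\max_{y\in A}y_\alpha\}$, and
$$\begin{aligned}K(x,y)&=\sum_\alpha\min\big(\rho_\alpha(x)^+,\rho_\alpha(y)^+\big)\\&=W(A\cup\{x\})+W(A\cup\{y\})-W(A)-W(A\cup\{x,y\}).\end{aligned}$$
Its entries lie in $\Gamma'=\Gamma+\Gamma-\Gamma-\Gamma$. Some initial state is true for $\{r\}$. For nonempty $V\subseteq X$, the move
$$\zeta_\alpha(x)=\min\Big(\rho_\alpha(x)^+,\ \max_{v\in V}\rho_\alpha(v)^+\Big)\tag{6}$$
takes a true state for $A$ to a true state for $A\cup V$.

**Pure moves.** Call $w$ *pure* if $K(w,w)>0$ and $w$ lies in exactly one set $P_\alpha$. In a true state, the move (6) for $V=\{w\}$ is $\zeta_\alpha=K(w,\cdot)$, with the other five functions zero. So this move can be computed from the state alone.

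From any state, perform such moves for as long as a pure point exists, abandoning the state if a move is illegal. Each move makes $K(w,w)$ zero, and diagonal entries never increase, so there are at most $n$ moves. Call a state without pure points *closed*.

**An enumeration principle.** Polynomially many hyperplanes divide a space $\mathbb R^c$ of fixed dimension into polynomially many faces, which can be listed in polynomial time. Suppose a matrix depends affinely on $p\in\mathbb R^c$ on each face. On a face, at most $c$ of its entries determine the rest. By linear programming we can therefore list all values of the matrix on that face with entries in $\Gamma'$, each with a rational witness $p$.

**Listing closed states.** We construct a polynomial list containing every true closed state. Guess the sets $P_\alpha$, the set of points in the box, and six points $u^\alpha\in A$ maximizing the respective coordinates. Let $p$ consist of the unknown coordinates of these six points.

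A point $x$ outside the box belongs to at least two sets $P_\alpha$. So two coordinates of $\pi(x)$ are specified entries of $p$. If $a$ is the third coordinate, the two equations
$$d(x,u^{\pm a})=\|\rho(x)\|_1+\|\pi(x)-u^{\pm a}\|_1$$
are linear in $\|\rho(x)\|_1$, $\pi_a(x)$ and $p$, with known signs. They determine $\|\rho(x)\|_1$ and $\pi_a(x)$ as affine functions of $p$. For $x,y$ outside the box,
$$2K(x,y)=\|\rho(x)\|_1+\|\rho(y)\|_1+\|\pi(x)-\pi(y)\|_1-d(x,y),$$
and all other entries vanish. The enumeration principle now gives the list.

**Leaving a state.** Consider a true state with $K\ne0$, and apply Lemma 4 to $Z=\rho(X)$. The norms and distances in $Z$ are $K(x,x)$ and $K(x,x)+K(y,y)-2K(x,y)$.

Guess points of $X$ representing $U$ and $V$. Guess also all the sign vectors in the lemma; they are given by boundedly many threshold sets, since $\rho_a(x)$ is monotone in $x_a$. Let $p$ consist of the unknown vectors in $U$.

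Each number (6) is zero, or plus or minus an entry of $p$, or determined by the lemma. The guessed signs tell us which case applies. So each is a computable affine function of $p$. Apply the enumeration principle to the hyperplanes $\zeta_\alpha(x)=0$ and $\zeta_\alpha(x)=\zeta_\alpha(y)$. Legality of the move and the new sets $P_\alpha$ depend only on the face. We obtain polynomially many legal moves, one of which leads to a true state for $A\cup V$.

**The search.** From each initial or listed state, generate moves by this procedure, keep the legal ones, and follow each by pure moves. Record a transition when the result is listed. Search for a path from an initial state to a state with $K=0$. Any such path yields an embedding. The true states provide such a path, since each transition brings at least one more point into the box. ∎

## 6. Reduction to graded spaces

**Proposition 6.** In polynomial time one can compute a set $\Gamma$ and a family $\mathcal H$ of height functions with the following property. If $X$ embeds, then either some embedding has all widths in $\Gamma$, or there is a graded embedding for some $h\in\mathcal H$.

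*Proof.* Fix $r\in X$. In an embedding, each gap between consecutive values of a coordinate defines a cut, which we identify with its side $S$ containing $r$. Let $\mathcal S$ be the family of these cuts, and let $\mu(S)$ be the total length of the gaps defining $S$. Then $d=\sum_S\mu(S)\delta_S$, where $\delta_S$ is the indicator of the pairs separated by $S$.

Any nonnegative weights on $\mathcal S$ are realized by a map to $\ell_1^3$. By Carathéodory's theorem, we may therefore choose the embedding $f$ so that the $\delta_S$ are linearly independent.

Break ties to obtain linear orders $<_1,<_2,<_3$. Let $\sigma(x,y)\in\{\pm1\}^3$ record how they compare distinct $x$ and $y$, so that $d(x,y)=\langle\sigma(x,y),x-y\rangle$. For a sign vector $\sigma$, call $y$ a *$\sigma$-neighbour* of $x$ if $y=x$ or $\sigma(x,y)=\pm\sigma$.

**Case 1: for some $\sigma$, every set of at most three points has a common $\sigma$-neighbour.** Reflect so that $\sigma=\mathbf 1$. Neighbours are then the comparable pairs in the intersection of the three orders.

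Suppose some $x$ has no common upper bound with $r$, and some $x'$ has no common lower bound with $r$. A common neighbour of $r,x,x'$ could then be neither above nor below $r$, which is absurd. So, after possibly negating $f$, every $x$ has a common upper bound with $r$. Consequently
$$\Sigma x-\Sigma r=\max_{y\ge r}\big(d(r,y)-d(y,x)\big).$$
Indeed, each term is at most the left side, and a common upper bound gives equality. The set $\{y:y\ge r\}$ is an intersection of three half-spaces. Let $\mathcal H$ consist of the functions obtained by this formula from all such intersections containing $r$.

**Case 2: there is no such $\sigma$.** Take a counterexample for each of the four pairs $\pm\sigma$, and let $A$ be their union. Then $|A|\le12$, and for each $x\notin A$ the vectors $\sigma(x,w)$, $w\in A$, are not all parallel.

The *extreme points* of a set are its first and last points in the three orders. Enlarge $A$ to $A'$ by adding the extreme points of $X$ and of all sets $\{y:y<_aw\}$ and $\{y:y>_aw\}$ with $w\in A$. The size of $A'$ is bounded by a constant.

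For $Y\subseteq X$ and $g:Y\to\mathbb R^3$, define signed weights $\mu_g$ on the cuts of $Y$. For each $a$ and each pair $x<_ay$ consecutive in $Y$, add $g_a(y)-g_a(x)$ to the weight of the cut between them.

*Claim.* Suppose $A'\subseteq Y$, the map $g$ vanishes on $A'$, and $\langle\sigma(x,y),g(x)-g(y)\rangle=0$ for all distinct $x,y\in Y$. Then $\mu_g=0$.

Suppose $g(x)\ne0$. This vector is orthogonal to two nonparallel sign vectors, so it is a multiple of some $\mathbf e_a\pm\mathbf e_b$. By symmetry take $\mathbf e_1-\mathbf e_2$. Call a pair *inverted* if $<_1$ and $<_2$ order it differently. Then $x$ is inverted with no point of $A'$.

Let $y\in Y$ be inverted with $x$, say $y<_1x<_2y$. Suppose $y$ is also inverted with some $w\in A$.

- If $w$ follows $x$ in both orders, then $w<_2y$. The $<_1$-first point of $\{z:z>_2w\}$ is then inverted with $x$.
- If $w$ precedes $x$ in both orders, then $y<_1w$. The $<_2$-last point of $\{z:z<_1w\}$ is then inverted with $x$.

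Both points lie in $A'$, a contradiction. So the vectors $\sigma(y,w)$, $w\in A$, span $(\mathbf e_1-\mathbf e_2)^\perp$, and $g(y)$ is a multiple of $\mathbf e_1-\mathbf e_2$. The equation for $x,y$ now gives $g(y)=g(x)$.

Thus $g$ is constant on the component of $x$ in the graph of inverted pairs of $Y$. Such a component is an interval in both orders, with the same set of predecessors in both. Consider the map equal to $g$ on this component and zero elsewhere. Its cut weights vanish, because its first two coordinates cancel. As $g$ is a sum of such maps, the claim follows.

Let $\mathcal U\subseteq\mathcal S$ be an up-set under inclusion. Since $\mathcal S$ is a union of six chains, $\mathcal U$ has at most six minimal members. Let $Y$ consist of $A'$, $r$, and the extreme points of those members. Every cut in $\mathcal S$ splits $Y$, and its trace on $Y$ decides whether it belongs to $\mathcal U$. Hence $\mu(\mathcal U)$ is a sum of weights $\mu_{f|Y}$.

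By the claim and linear algebra,
$$\mu(\mathcal U)=\phi_{\mathcal U}(p),\qquad p=f|_{A'},$$
where $\phi_{\mathcal U}$ is a linear combination of the entries of $p$ and the distances in $Y$. Since $|Y|$ is bounded, there are only finitely many order types. So all coefficients can be taken from one fixed finite set of rationals.

Put $\mathcal U_x=\{S\in\mathcal S:x\in S\}$. The true $p$ satisfies the linear system
$$\phi_\emptyset=0,\qquad\phi_{\mathcal U}+\phi_{\mathcal U'}=\phi_{\mathcal U\cup\mathcal U'}+\phi_{\mathcal U\cap\mathcal U'},\qquad\phi_{\mathcal U_x\cup\mathcal U_y}-\phi_{\mathcal U_x\cap\mathcal U_y}=d(x,y),$$
taken over all up-sets and all $x,y$. There are boundedly many unknowns. By Cramer's rule, there is a solution $p'$ whose entries are combinations of boundedly many distances, with coefficients from a fixed finite set.

Removing minimal members one at a time, the first two equations give $\phi_{\mathcal U}(p')=\sum_{S\in\mathcal U}\mu'(S)$ for some real weights $\mu'$. The third gives $\sum_S\mu'(S)\delta_S=d$. By linear independence, $\mu'=\mu$. Therefore every width
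$$W(B)=\mu\Big(\bigcup_{x\in B}\mathcal U_x\Big)-\mu\Big(\bigcap_{x\in B}\mathcal U_x\Big)$$
is a combination of boundedly many distances with coefficients from a fixed finite set. Let $\Gamma$ consist of these polynomially many combinations. ∎

## 7. Graded spaces

By Propositions 5 and 6, Theorem 1 follows from the next result.

**Proposition 7.** If a rational graded space has a graded embedding into $\ell_1^3$, one can be found in polynomial time.

The difficulty is that $m(V)$ can vary continuously for a triple $V$, and constraints on it can propagate through long sequences of triples. We will track this propagation by shortest paths.

### 7.1 Loose triples

A *term* is a number $h(x)$ or $E(x,y)$. Let $\mathcal T_j$ be the set of signed sums of at most $j$ terms. In a graded embedding,
$$m(\{x,y\})=h(x)-E(x,y),\qquad M(\{x,y\})=h(y)+E(x,y).$$
For a triple $V=\{x,y,z\}$,
$$M(V)-m(V)=\tau(V)=E(x,y)+E(y,z)+E(z,x).$$

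Suppose some member of $V$ is minimal in two coordinates, or maximal in two, allowing ties. Then $m(V)$ or $M(V)$ equals that of a pair, so $m(V)\in\mathcal T_5$. Otherwise call $V$ *cyclic*. After naming its points and permuting coordinates, a cyclic triple has the form
$$z_1<x_1<y_1,\qquad x_2<y_2<z_2,\qquad y_3<z_3<x_3.\tag{7}$$

**Lemma 8.** Given a graded space and a finite set $\Lambda\subset\mathbb Q$, one can find a graded embedding in polynomial time whenever there is one with $m(V)\in\Lambda$ for all cyclic triples.

*Proof.* Let $R=\operatorname{diam}X+1$. Add two points at heights $\min h-3R$ and $\max h+3R$, whose distances to all points are the height differences. Every graded embedding extends to these points, and they lie in no cyclic triple. Conversely, every embedding of the enlarged space becomes graded after reflection and translation.

Each of $m(A)$ and $M(A)$ is attained on a subset of at most three points. So $\Lambda$ yields a polynomial list of widths, and Proposition 5 applies. ∎

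Fix a graded embedding. Call a triple *loose* if neither $m(V)$ nor $M(V)$ lies in $\mathcal T_{20}$. Loose triples are cyclic. Below, a quantity is called *known* when the argument expresses it as a signed sum of terms. We obtain contradictions by showing that $m(V)$ or $M(V)$ is known for a loose $V$; none of these expressions uses more than 20 terms.

For a loose triple, none of the six gaps in (7) can be known. For example,
$$y_2-x_2=m(\{y,z\})-m(V),\qquad z_2-y_2=M(V)-M(\{x,y\}).$$

A pair is an *$a$-edge* if it can be named $u,w$ so that $u_a\ge w_a$ and $u_b\le w_b$ for both $b\ne a$. Then $u_a-w_a=E(u,w)$ is known.

Let $V$ be as in (7), with coordinatewise median $V^0=(x_1,y_2,z_3)$. A point $w$ is a *substitute for $x$* if
$$z_1<w_1<y_1,\qquad w_2<y_2,\qquad w_3>z_3.$$
Its *axis* is 1, its *low coordinate* is 2, and its *high coordinate* is 3. It has a 2-edge to $z$ and a 3-edge to $y$. The point $x$ is a substitute for itself. Substitutes for $y$ and $z$ are defined cyclically.

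A point $w$ is *after $V$* if $w>V^0$ and $w\not\le V^+$. It is *before $V$* if $w<V^0$ and $w\not\ge V^-$.

**Lemma 9.** Let $V$ be loose.

(a) Every point is before $V$, after $V$, or a substitute for one member of $V$. These possibilities are exclusive.

(b) If $u$ is a substitute with axis $a$ and $uw$ is an $a$-edge, then $w$ is a substitute for the same member.

(c) A point has the same axis in all loose triples in which it is a substitute.

(d) Let $w>V^0$. If $w_b\le V_b^+$, then $w_b-V_b^+$ is known. If this inequality holds in two coordinates, the difference in the third cannot be known.

*Proof.* (d) If $v$ is the highest member in coordinate $b$, then $E(v,w)=(V_b^+-w_b)^+$. If all three differences were known, $M(V)$ would be known.

(a) Suppose $w_2\le y_2$ and $w_3\ge z_3$. If $w_1\ge y_1$, then $wy$ and $wz$ are both 2-edges. If $w_1\le z_1$, both are 3-edges. Either way a gap is known. Hence $z_1<w_1<y_1$. Now $wz$ is a 2-edge and $wy$ is a 3-edge, which likewise excludes $w_2=y_2$ and $w_3=z_3$. So $w$ is a substitute for $x$.

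If neither this hypothesis nor its two cyclic versions hold, then $w>V^0$ or $w<V^0$. Part (d) excludes $V^0<w\le V^+$, and its mirror image excludes $V^-\le w<V^0$. The signs of $w-V^0$ show that the possibilities are exclusive.

(b) Let $u$ be a substitute for $x$. The numbers $u_2-z_2$, $u_3-y_3$ and $\Sigma(u-z)$ are known. So $u_1-z_1$ differs from the gap $z_3-y_3$ by a known number. Since $yz$ is a 1-edge, it follows that
$$\text{no point has 1-edges both to }u\text{ and to one of }y,z.\tag{8}$$
Suppose $w_1\ge u_1$, $w_2\le u_2$ and $w_3\le u_3$. Then $w_2<y_2$. Also $w_3>z_3$, since otherwise $wz$ would be a 1-edge. By the proof of (a), $w$ is a substitute for $x$. The other orientation of the edge is symmetric.

(c) Suppose the same $u$ has axis $b\ne1$ in a loose triple $V'$. It has a $b$-edge to some $v\in\{y,z\}$. By (b), $u$ and $v$ are substitutes for the same member of $V'$. So they have 1-edges to a common member of $V'$, contradicting (8). ∎

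### 7.2 Propagation

Define a digraph $G$ on the triples of $X$, using only $d$ and $h$. It has two kinds of arcs $V\to V'$.

- If $|V\cup V'|=4$, there is an arc of length $\tau(V\cup V')-\tau(V')$.
- If $V=\{t^1,t^2,t^3\}$ and $V'=\{b^1,b^2,b^3\}$, with $E(t^i,b^j)>0$ exactly when $i=j$, there is an arc of length $\tau(V)-\sum_iE(t^i,b^i)$.

In every graded embedding, $m(V')-m(V)$ is at most the length of the arc. For the first kind this follows from (2).

For the second kind equality holds, by the usual argument for the standard example of order dimension three. In a coordinate where $t^i>b^i$, we have $t^j\le b^i<t^i\le b^j$ for $j\ne i$. So each $i$ has exactly one such coordinate, and these coordinates are distinct. Hence $M(V)-m(V')=\sum_iE(t^i,b^i)$.

We may thus reject if $G$ has a negative cycle. Call an arc *tight* if equality holds in our embedding. If a path of tight arcs leads from $V$ to $V'$, then
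$$m(V')-m(V)=\operatorname{dist}_G(V,V').\tag{9}$$

A point *beats* a member of a cyclic triple if it is strictly lower in that member's low coordinate and strictly higher in its high coordinate. The triple is *wide* if no member is beaten.

A loose triple $V$ is *terminal* if all its substitutes are $\le V^+$, and there is a coordinate $a$ such that $w_a\ge V_a^+$ for every $w$ after $V$.

**Lemma 10.** Let $V$ be loose, wide and not terminal. There is a tight arc $V\to V'$ with $V^-\le V'^-$, $V^+\le V'^+$ and $V^+\ne V'^+$. If $V'$ is loose, then it is wide, and:

1. every point after $V'$ is after $V$;
2. every point before $V$ is before $V'$;
3. no point is both after $V$ and before $V'$.

*Proof.* **Case 1: some substitute is not $\le V^+$.** Say it is a substitute for $x$ in (7). Choose a substitute $x'$ for $x$ with $x_3'$ largest, and put $V'=\{x',y,z\}$. Then $x_3'>x_3$, and $x_2'\ge x_2$ by wideness. This gives the inequalities between the corners, and $M(V')-m(V)=W(V\cup V')$.

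Consider the tour visiting $z$, then $x,x'$ in increasing order of their first coordinates, then $y$. It traverses the range of each coordinate exactly twice. So the arc is tight. A point beating $x'$ would be a substitute with a larger third coordinate, so $V'$ is wide.

Let $w$ be after $V'$, so that $w_1>x_1'$, $w_2>y_2$ and $w_3>z_3$. If $w$ is not after $V$, it must be a substitute for $z$ in $V$. Then $w_3<x_3\le x_3'$, so $wx'$ is a 3-edge. By Lemma 9(b), $x'$ would be a substitute for $z$, which is false. This proves 1. The mirror argument, using $x_2\le x_2'$, proves 2. Statement 3 holds because the two medians have the same second coordinate.

**Case 2: all substitutes are $\le V^+$.** The set $H$ of points after $V$ then consists of all points not $\le V^+$. Since $V$ is not terminal, $H$ is nonempty, and a point $b^a\in H$ minimizing coordinate $a$ has $b^a_a<V_a^+$.

We claim that each $w\in H$ exceeds $V^+$ in at least two coordinates. Otherwise, permute coordinates so that $w_1\le V_1^+$, $w_2\le V_2^+$, and $b=b^3$ has $b_1>V_1^+$.

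- If $b_2\ge w_2$, then $wb$ is a 3-edge. So $w_3-V_3^+$ is known, contrary to Lemma 9(d) for $w$.
- If $b_2<w_2$, then $wb$ is a 1-edge. So $b_1-V_1^+$ is known, contrary to Lemma 9(d) for $b$.

Thus $b^a$ exceeds $V^+$ in both coordinates other than $a$. Put $V'=\{b^1,b^2,b^3\}$, and let $t^a$ be the highest member of $V$ in coordinate $a$. These points define an arc of the second kind, which is tight. We have $V^0<V'^-$ and $V^+<V'^0$, which give the corner inequalities and statements 1 and 2.

Every point of $H$ is $\ge V'^-$, which gives 3. Finally, a point beating $b^a$ would belong to $H$ and be lower in coordinate $a$. So $V'$ is wide. ∎

Negating the embedding and the heights gives the downward version of this lemma, with a tight arc entering $V$.

### 7.3 A minimal embedding

List the nonempty subsets $D\subseteq X$ in order of nonincreasing size. Choose a graded embedding $f$ that minimizes the sequence $(M(D))_D$ lexicographically. It exists because graded embeddings form a compact set modulo translations of coordinate sum zero.

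For $L\subseteq X$ and $v=(v^1,v^2,v^3)\in X^3$, call a number $\theta$ *feasible for $(L,v)$* if there are a graded embedding $g$ of $L$ and a point $o\in\mathbb R^3$ such that
$$\Sigma o=\theta,\qquad(g_a(u)-o_a)^+=E(u,v^a)\quad(u\in L,\ a=1,2,3).\tag{10}$$

Let $J$ be a loose triple of $f$. Let $L$ be the set of points before it, and let $v^a$ be its lowest member in coordinate $a$. Call $J$ a *joint*, with data $(L,v)$, if

- $L$ is nonempty and all points outside $L$ are $\ge J^-$, and
- $L^+\ge J^-$, with equality in some coordinate.

For a joint, $f|_L$ and $o=J^-$ satisfy (10), and
$$M(L)=m(J)+\sum_a\max_{u\in L}E(u,v^a).\tag{11}$$

**Lemma 11.** For every joint $J$, the number $m(J)$ is the least feasible number for its data.

*Proof.* Suppose $g,o$ satisfy (10) with $\Sigma o=m(J)-\lambda$ and $\lambda>0$. Choose $a$ with $L_a^+=J_a^-$, so that $E(u,v^a)=0$ on $L$. Translate $g$ and $o$, preserving heights, so that $o=J^--\lambda\mathbf e_a$. Then $g(u)$ and $f(u)$ have the same coordinatewise maximum with $J^-$, for every $u\in L$.

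All other points $w$ are $\ge J^-$. So replacing $f|_L$ by $g$ preserves $\sum_b(u_b-w_b)^+$ for $u\in L$, $w\notin L$, and gives a graded embedding of $X$. It preserves $M(D)$ whenever $D\not\subseteq L$. By (10) and (11), it lowers $M(L)$. This contradicts minimality. ∎

**Lemma 12.** Every triple $V$ satisfies
$$m(V)\in\gamma\pm\delta+\mathcal T_{30},$$
where $\delta$ is zero or a finite distance in $G$. Here either $\gamma=0$, or $V$ is loose and $\gamma=m(J)$ for a joint with $J^-\le V^-$.

*Proof.* A triple that is not loose has $m\in\mathcal T_{23}$, so assume $V$ is loose.

If a member is beaten, replace it by the beating point that is highest in its high coordinate. This point is a substitute and is itself unbeaten. The replacement does not raise $V^-$, and it changes $m(V)$ by a difference of two terms. After at most three replacements we reach a triple that is not loose, and are done, or one that is loose and wide.

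From there apply Lemma 10 repeatedly, both upward and downward. Both processes terminate because the corners move monotonically. If either reaches a triple that is not loose, (9) finishes the proof.

Otherwise we have a tight path $V_0,\dots,V_l$ of loose triples through our wide triple. Here $V_l$ is terminal, $V_0$ satisfies the mirror condition, and $V_0^-\le V^-$. If $V_0$ is a joint, (9) again finishes the proof. Suppose it is not. We will deform $f$ and contradict minimality.

Let $H$ be the set of points after $V_l$, and let $L$ be the set of points before $V_0$. By statements 1–3 of Lemma 10, the space is partitioned into $L$, $H$, and the points that are substitutes in some $V_i$. The latter have well-defined axes by Lemma 9(c).

Since $V_l$ is terminal, there is a coordinate in which every point of $H$ is weakly above every point outside $H$. Assign this coordinate as the axis of all points of $H$. Since $V_0$ satisfies the mirror condition and is not a joint, there is a coordinate in which every point of $L$ is strictly below every point outside $L$. Assign it as the axis of all points of $L$.

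We claim that any two points with different axes can be named $w,u$, with respective axes $a,b$, so that
$$w_a\ge u_a,\qquad w_b>u_b.\tag{12}$$

*Two substitutes.* If they were not strictly ordered in the same way in coordinates $a$ and $b$, they would form an $a$-edge or a $b$-edge. This contradicts Lemma 9(b),(c).

*A point $w\in H$ and a point $u\in L$.* Here $u<V_l^0<w$.

*A point $w\in H$ and a substitute $u$.* We have $w_a\ge u_a$. Suppose $w_b\le u_b$, and let $c$ be the third coordinate. If $w_c\ge u_c$, then $uw$ is a $b$-edge, contrary to Lemma 9(b). So $w_c<u_c$, and $uw$ is an $a$-edge.

Now $u$ exceeds $V_l^0$ in coordinates $b,c$, and $u\notin H$. It is therefore a substitute in $V_l$ with low coordinate $a$, and has an $a$-edge to the highest member in that coordinate. Hence $w_a-(V_l^+)_a$ is known. But $w\le u\le V_l^+$ in coordinates $b,c$, which contradicts Lemma 9(d).

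*A substitute $w$ and a point $u\in L$.* We have $w_b>u_b$ by the choice of axis, and the mirror argument gives $w_a>u_a$.

This proves (12). Move each point of axis $a$ by $\varepsilon(\mathbf e_a-\frac13\mathbf 1)$, for small $\varepsilon>0$. Heights are preserved, as are distances between points with equal axes. For a pair as in (12), the distance grows by $\varepsilon$ in coordinate $a$ and shrinks by $\varepsilon$ in coordinate $b$. So the result is a graded embedding.

The maximum of a set $D$ in coordinate $a$ changes by $2\varepsilon/3$ if a point of axis $a$ attains it, and by $-\varepsilon/3$ otherwise. By (12), the first case occurs in at most one coordinate. Thus no $M(D)$ increases, while $M(V_0)$ decreases by $\varepsilon$. This contradicts minimality. ∎

### 7.4 Proof of Proposition 7

We certify feasibility by planting pure points once more. Let $R=\operatorname{diam}X+1$. Given $L,v,\theta$, adjoin to $L$ a point $t$ of height $\theta+3R$ and points $c^1,c^2,c^3$ of height $\theta+2R$. Define the new distances through
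$$E(\cdot,t)=0,\qquad E(c^a,c^b)=R\quad(a\ne b),\qquad E(u,c^a)=E(u,v^a)\quad(u\in L).$$
Discard this auxiliary space if it is not a metric space.

In a graded embedding of it, the nonnegative vectors $t-c^a$ have norm $R$ and mutual distance $2R$. Their supports are disjoint, so after permuting coordinates they are $R\mathbf e_a$. Then $o=t-R\mathbf 1$ satisfies (10), and $\theta$ is feasible.

Conversely, for a joint $J$ and $\theta=m(J)$, the map $f|_L$ extends by $t=J^-+R\mathbf 1$ and $c^a=t-R\mathbf e_a$. Each new point is maximal in at least two coordinates, so it lies in no cyclic triple.

**The algorithm.** Consider all pairs $(L,v)$ where $L$ is a union of three half-spaces. These include the data of every joint, since there $L=\{u:u\not\ge J^-\}$. We store at most one number for each pair. For $j=1,\dots,n$, let
$$\Lambda_j=\bigcup_{\gamma,\delta}\,(\gamma\pm\delta+\mathcal T_{30}),$$
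where $\gamma$ is zero or a number stored for a pair with $|L|<j$, and $\delta$ is zero or a finite distance in $G$.

For each pair with $|L|=j$ and each $\theta\in\Lambda_j+\mathcal T_6$, run Lemma 8 on the auxiliary space with the list $\Lambda_j$. Store the least successful $\theta$, if there is one. Finally, run Lemma 8 on $X$ with the list $\Lambda_{n+1}$, defined in the same way.

There are polynomially many pairs, so all lists have polynomial size. Each round adds only polynomially many terms to any number. Hence the algorithm runs in polynomial time, and any output is a graded embedding.

**Correctness.** We show by induction on $|L|$ that the number stored for the data $(L,v)$ of a joint $J$ is $m(J)$.

Let $V\subseteq L$ be loose. Each $v^a$ exceeds $V^+$ in two coordinates, so it is after $V$ by Lemma 9(a). Thus $J^->V^-$. If Lemma 12 uses a joint $J'$ for $V$, then $J'^-\le V^-<J^-$. The set of points before $J'$ is therefore contained in $L\setminus V$, and by induction $m(J')$ has already been stored.

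It follows that $m(V)\in\Lambda_{|L|}$ for every nonempty $V\subseteq L$ with at most three points. Since $M(L)=m(V)+\tau(V)$ for one such set, (11) gives $m(J)\in\Lambda_{|L|}+\mathcal T_6$. So the test for $\theta=m(J)$ is run, and it succeeds. By Lemma 11, no smaller value succeeds. This completes the induction.

By Lemma 12, $\Lambda_{n+1}$ now contains $m(V)$ for every triple of $f$, so the final call succeeds. This proves Proposition 7 and Theorem 1. ∎
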